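\documentclass[12pt,oneside]{book}
\usepackage{amsmath,amssymb}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\F{\mathbb F}
\def\CO{\mathcal O}\def\CU{\mathcal U}\def\CC{\mathcal C}\def\CF{\mathcal F}\def\CB{\mathcal B}
\def\ep{\varepsilon}\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}
\def\ka{\kappa}\def\la{\lambda}\def\La{\Lambda}\def\si{\sigma}\def\om{\omega}
\def\disc{\operatorname{disc}}\def\lle{\preccurlyeq}
\def\prf{\noindent{\bf Proof: }}\def\qed{\hfill$\square$\medskip}
\newtheorem{main}{Theorem}\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Class Numbers of Orders\\ in Quartic Fields of Unit Rank Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
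\frontmatter
\tableofcontents

\chapter{Introduction}

We prove an asymptotic formula for class numbers, ordered by regulator, in quartic fields of unit rank two. We also identify the orders which produce the main term. We begin with the earlier work.

For an order $\CO$ in a number field let $h(\CO)$ be the order of its Picard group and $R(\CO)$ its regulator. The class number formula gives access only to the product $h(\CO)R(\CO)$, and the mean value theorem of Gauss and Siegel (\cite{Siegel}) is about this product. Sarnak (\cite{Sarnak}) found that the class number can be averaged by itself if the orders are arranged by regulator. For real quadratic orders
$$
\sum_{R(\CO)\le x}h(\CO)\sim\frac{e^{2x}}{2x}.
$$
For complex cubic orders the corresponding sum is asymptotic to $e^{3x}/3x$. This was shown by Deitmar (\cite{D02}) with local conditions and weights, and by Deitmar and Hoffmann (\cite{DH}) without them. Pavey (\cite{Pavey}, see also \cite{DP}) obtained $e^{4x}/8x$ for totally complex quartic fields without a real quadratic subfield, again with local conditions and weights.

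These are the three signatures of unit rank one, in which the regulator is the length of a closed geodesic. As Pavey points out, the method stops there. In higher rank the regulator is the volume of a flat torus. The prime geodesic theorems of \cite{D04}, \cite{DGS} and \cite{DL} count individual units with the weight $h(\CO)R(\CO)$, so they do not separate the two invariants. For the ordering by volume one has finiteness theorems (\cite{Remak}, \cite{Spatzier}, \cite{Oh}) and, in the cubic case, equidistribution (\cite{ELMV}). The gap between the two orderings is discussed in \cite{DGL}. We know of no published asymptotic formula for the ordering by regulator in unit rank greater than one.

Let $\CC$ be the set of isomorphism classes of quartic fields which have exactly two real embeddings and no quadratic subfield. These fields have unit rank two. Let $O$ be the set of all their orders. No local conditions are imposed.

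\begin{main}\textnormal{(Main Theorem)}\label{thmA}
There is a constant $C>0$ such that, as $x\to\infty$,
$$
\pi(x)=\sum_{\substack{\CO\in O\\ R(\CO)\le x}}h(\CO)\ \sim\ C\,\frac{e^{4\sqrt x}}{x}.
$$
\end{main}

The constant is a convergent series of Euler products, given in Theorem \ref{thm:final}.

Let $\tilde h(\CO)$ be the number of classes of full lattices whose ring of multipliers is $\CO$. These classes give compact orbits of the Cartan subgroup $(\R^\times\times\R^\times\times\C^\times)/\R^\times$ on ${\rm PGL}_4(\R)/{\rm PGL}_4(\Z)$, of volume proportional to $R(\CO)$. The next theorem therefore counts such orbits by volume.

\begin{main}\label{thmB}
Theorem \ref{thmA} holds with $\tilde h$ in place of $h$ and a constant $\tilde C>0$ in place of $C$.
\end{main}

Almost all classes come from orders of a very special kind.

\begin{main}\label{thmC}
For every $\vartheta>0$ there is $\de>0$ with the following property. In Theorems \ref{thmA} and \ref{thmB}, all but $O(e^{(4-\de)\sqrt x})$ of the sum comes from orders with a system of fundamental units $u_1,u_2$ satisfying
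$$
a_1u_1+a_2u_2+a_3=0,
$$
where the $a_i$ are positive integers with $a_1a_2a_3\le e^{\vartheta\sqrt x}$.
\end{main}

An example explains the size of the main term. Let $z$ be a root of $Z(Z-1)(Z^2+sZ+t)+1$, where $s^2<4t$. Then $z$ and $1-z$ are units, their regulator is about $\log^2t$, and the discriminant is typically of size $t^5$. There are about $T^{3/2}$ such polynomials with $t\le T=e^{\sqrt x}$, and each should carry about $T^{5/2}/x$ classes. The difficulty is to show that nothing else contributes as much. The usual bound for the discriminant in terms of the smallest unit (\cite{Remak}, \cite{Cusick}) leads only to the exponent $5.37$ in place of $4$.

The proof makes no use of a trace formula. In Chapter 1 we reduce to orders generated by their units and prove two lemmas on plane lattices.

In Chapter 2 we treat discriminants below $T^4$. We count units whose minimal polynomial has a discriminant much smaller than expected, or divisible by a large square. This is a quartic counterpart of Hooley's count of small solutions of Pell's equation (\cite{Hooley}), and is related to the tail estimates of \cite{BSW}. We use Bhargava's resolvent rings (\cite{Bhargava}) and, as in \cite{Greaves}, short vectors in congruence lattices.

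In Chapter 3 we treat the larger discriminants. Here a determinant formed from four units is too small to be non-zero. The resulting linear relation leads to Theorem \ref{thmC}.

In Chapter 4 we average the class number formula over the remaining families. Their cubic analogues were studied by David and Shapira (\cite{DS}). As in \cite{Daileda}, the residues of the zeta functions are replaced by short Euler products. For this we use a theorem of Lemke Oliver, Thorner and Zaman (\cite{LTZ}).

We obtain no error term in Theorem \ref{thmA}, and we do not treat the sum over maximal orders alone. Fields with a real quadratic subfield are left out, as in \cite{Pavey}. In them one unit comes from the subfield, which makes the problem one of relative rank one.

\mainmatter

\chapter{Class Numbers and Lattices of Units}

Throughout, $x$ is large, $L=\sqrt x$, $T=e^L$, and $\lg$ is the logarithm to base $T$. We write $A\lle B$ if $A\ll_\epsilon T^\epsilon B$ for every $\epsilon>0$. The letter $h$ stands for either $h$ or $\tilde h$, and $D(\CO)$ is the absolute value of the discriminant of $\CO$.

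Let $K\in\CC$. Its Galois group is primitive and contains a transposition, so it is $S_4$. Thus $K$ has no non-trivial automorphism and is generated by each of its irrational elements.

A \emph{unit order} is an order $\CU\in O$ generated as a ring by its units, so that $\CU=\Z[\ep,\eta]$ for any system of fundamental units $\ep,\eta$. Each $\CO\in O$ contains exactly one unit order with the same unit group. Regulators are bounded below, and $\Z^2$ has $O(x^2)$ subgroups of index $O(x)$. Hence a field contains $O(x^2)$ unit orders with $R(\CU)\le x$.

\section{Modules over an order with two generators}

For monogenic orders, bounds of the following kind are due to Yun (\cite{Yun}).

\begin{lemma}\label{lem:modules}
Let $S=\Z_p[\ep,\eta]$ be an order of index $p^j$ in the maximal order $\tilde S$ of a quartic \'etale $\Q_p$-algebra. Put $E(S)=\sum_M[M:S]^{-1}$, summed over the $S$-modules $M$ with $S\subset M\subset\tilde S$. Then $E(S)\ll(j+1)^4$. If $S$ is generated by one element, then $E(S)=1+O(j^3/p)$. The implied constants are absolute.
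\end{lemma}

\prf We first arrange that, if $S$ is local with residue field $\F_p$, its maximal ideal $\mathfrak m$ contains an element $\theta$ with $\theta^2\notin pS$. We may take $\ep,\eta\in\mathfrak m$. As $S$ has rank four, $\mathfrak m^2\not\subset pS$. So if there is no such $\theta$, then $p=2$ and $1,\ep,\eta,\ep\eta$ is a basis. The coefficient of $\ep\eta$ in $\theta^2$ is then $2$ modulo $4$ for some $\theta\in\{\ep,\eta,\ep+\eta\}$. The subring $S'=\Z_2+\Z_2\theta+2S$ has index $4$, and $\theta^2\notin2S'$. Since $E(S)\le4E(S')$, we may replace $S$ by $S'$. The two generators are not used again.

Let $N(l)$ count the $M$ for which $M/S$ is cyclic of order $q=p^l>1$. Such an $M$ equals $S+\Z_py/q$, where $y$ is a primitive common eigenvector of $S$ on $S/qS$. If $S=\Z_p[\theta]$, the eigenvalue of $\theta$ determines $y$ up to a scalar, and so $N(l)\le4q/p$.

In general we claim that $N(l)\ll(l+1)q$. The module $M/S$ is supported on one local factor of $S$, with residue field $\F_p$, and we may assume that this factor is $S$. If it has rank at most three, then $S/\Z_p$ has only $O(q)$ overlattices of index $q$. If it has rank four and $S\ne\Z_p[\theta]$, then $\theta$ acts on $S/pS$ with Jordan blocks of sizes $3$ and $1$. Over $\Z_p[[r]]$ the matrix of $\theta-r$ is therefore equivalent to the direct sum of an identity matrix and a $2\times2$ matrix, one of whose entries has a simple zero at $r=0$ modulo $p$. This entry is a unit times $r-r_0$. Hence $O(\gcd(r-r_0,q))$ eigenlines have the eigenvalue $r$. Summing over $r$ modulo $q$ proves the claim.

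Since $M\cap\Q_p=\Z_p$, every $M/S$ has a type $(p^\al,p^\be,p^\ga)$ with $j\ge\al\ge\be\ge\ga\ge0$. Put $M_1=S+p^\be M$. Then $M_1/S$ is cyclic of order $p^{\al-\be}$ and $M/M_1$ has type $(p^\be,p^\be,p^\ga)$. The rank three lattice $M_1/\Z_p$ has $O(p^{2(\be-\ga)})$ overlattices of this type. So each type contributes $O((j+1)p^{-3\ga})$ to $E(S)$, which proves the first assertion.

Let $S=\Z_p[\theta]$. The types with $\ga>0$, or with $\al>\be=0$, now contribute $O(1/p)$ each. Let $\be>\ga=0$. The $p$-torsion of $M/S$ corresponds to one of the $O(1)$ ideals of $S/pS$, and its image in $M/M_1$ is non-zero. So $M/M_1$ contains one of $O(1)$ given elements of order $p$. By symmetry under ${\rm GL}_3(\Z_p)$, a given element lies in a proportion $(p^2-1)/(p^3-1)$ of the overlattices. These types too contribute $O(1/p)$ each.\qed

\section{The class number formula}

For $S$ as above let $N_p$ be the number of $S$-lattices $M$ with $M\tilde S=\tilde S$. When working with the Picard group we count only those $M$ which are free over their ring of multipliers. Put
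$$
n_p=p^{-j}N_p,\qquad w_p=n_p\Big(1-\frac1p\Big)\prod_{\mathfrak P}\Big(1-\frac1{N\mathfrak P}\Big)^{-1},
$$
where $\mathfrak P$ runs over the maximal ideals of $\tilde S$. If $j=0$ then $n_p=1$.

\begin{proposition}\label{pro:class}
We have $(1-1/p)^4\le n_p\ll(j+1)^4$, and $n_p=1+O(j^3/p)$ if $S$ is monogenic. For $\CU=\Z[\ep,\eta]\in O$,
\begin{equation}\label{eq:class}
\sum_{\CO\supset\CU}h(\CO)R(\CO)=\frac{\sqrt{D(\CU)}}{4\pi}\prod_pw_p(\CU\otimes\Z_p),
\end{equation}
where the primes are taken in increasing order. In particular $\sum_{\CO\supset\CU}h(\CO)\ll_\epsilon D(\CU)^{1/2+\epsilon}$.
\end{proposition}

\prf The lower bound follows from $N_p\ge[\tilde S^\times:S^\times]$. Give $\tilde S$ measure one. For $p\ge5$ the units of $\tilde S$ fill a proportion at least $1-4/p$ of each $M$. If $y\in M$ is such a unit then $S\subset y^{-1}M\subset\tilde S$. Hence
$$
(1-4/p)N_p\le\int_{\tilde S^\times}\sum_{M\ni y}[\tilde S:M]\,dy\le p^jE(S).
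$$
For $p\le3$, at least half of the $y\in M$ divide $p^3$ in $\tilde S$. Then $y^{-1}M\subset p^{-3}\tilde S$ is determined up to $O(1)$ choices by its intersection with $\tilde S$, and the same argument gives $N_p\ll p^jE(S)$. Now apply Lemma \ref{lem:modules}.

For each ideal $\mathfrak a$ of $\CO_K$ there are $\prod_pN_p$ lattices $M$ of the kind being counted with $M\CO_K=\mathfrak a$. If $M$ has ring of multipliers $\CO$, its orbit under $\CO_K^\times$ has $R(\CO)/R(\CO_K)$ elements. So the left side of (\ref{eq:class}) is $h(\CO_K)R(\CO_K)\prod_pN_p$, and (\ref{eq:class}) follows from the analytic class number formula. The last assertion holds because the residue of $\zeta_K$ is $O(\log^3D(\CO_K))$.\qed

Define $d=d(\CU)$ by $\sqrt{D(\CU)}=T^d$. For upper bounds it now suffices to sum $T^d$ over unit orders with $R(\CU)\le x$.

\section{The lattice of units}

Let $u^{(1)},u^{(2)}$ be the real conjugates of $u\in K^\times$ and $u^{(3)}$ a complex one. Put
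$$
\la(u)=\big(\lg|u^{(1)}/u^{(3)}|,\ \lg|u^{(2)}/u^{(3)}|\big).
$$
The lattice $\La=\la(\CU^\times)$ has covolume $2R(\CU)/x\le2$.

For $v\in\R^2$ put $c=(v_1+v_2)/4$, and let $m_j(v)$ be the sum of the $j$ largest of the numbers $v_1-c$, $v_2-c$, $-c$, $-c$. This is convex in $v$ and concave in $j$, with $m_0=m_4=0$ and $m_j(-v)=m_{4-j}(v)$. Put
$$
\rho(v)=m_1+m_2+m_3=|v_1|+|v_2|+\tfrac12|v_1-v_2|,\qquad\mu(v)=\max_jm_j(v),
$$
and let $\rho(\La)$ be the minimum of $\rho$ on $\La\smallsetminus\{0\}$. A unit $\ep\ne\pm1$ with $\la(\ep)=v$ has conjugates of absolute values $T^{m_j-m_{j-1}}$. So its minimal polynomial $f=X^4+c_1X^3+c_2X^2+c_3X+c_4$ satisfies
\begin{equation}\label{eq:box}
c_j\ll X_j:=T^{m_j(v)},\qquad c_4=\pm1,\qquad\disc f\ll T^{2\rho(v)}.
\end{equation}
In particular $d\le\rho(\La)+o(1)$.

\begin{lemma}\label{lem:mink}
Let $\La$ have covolume at most $2$. Then $\rho(\La)<2.684$. Further, $\La$ contains a vector $v\ne0$ with $\rho(v)\le2.822$ and $\rho(v)+\mu(v)\le3.95$.
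\end{lemma}

\prf The hexagon $\rho\le1$ has area $10/9$, so $\rho(\La)^2\le7.2$ by Minkowski's theorem. The polygon with vertices $\pm(\frac49,0)$, $\pm(\frac37,\frac17)$, $\pm(\frac13,\frac13)$, $\pm(\frac17,\frac37)$, $\pm(0,\frac49)$ has area $292/567>8/3.95^2$. At its vertices $\rho\le5/7$ and $\rho+\mu=1$. Apply Minkowski's theorem again.\qed

For $v,v'\in\R^2$ define
$$
P(v,v')=\max\big\{|v_1|,\ |v_2|,\ |v_1-v_2|,\ v_1'+|v_2|,\ v_2'+|v_1|\big\}-\tfrac14(v_1'+v_2').
$$
Let $\ep,\eta$ be units with $\la(\ep)=v$ and $\la(\eta)=v'$. Then $T^P$ is the absolute value of the largest of the $24$ terms in the determinant formed from the conjugates of $\ep^{-1},1,\ep,\eta$.

\begin{lemma}\label{lem:basis}
There is $\de_0\in(0,0.01)$ such that every lattice $\La$ of covolume at most $2$ with $\rho(\La)\ge2-\de_0$ has a basis $v,v'$ with
$$
P(v,v')\le2-\de_0,\qquad\rho(v)\le3.3,\qquad\mu(v)+\rho(\La)\le4-\de_0.
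$$
\end{lemma}

\prf By Mahler's compactness theorem it suffices to assume $\rho(\La)\ge2$ and to obtain $P<2$, $\rho(v)<3.3$ and $\mu(v)+\rho(\La)<4$. The last condition holds whenever $\mu(v)\le21/16$. We are free to interchange the coordinates.

Take a non-zero $(x_1,y_1)\in\La$ of least maximum norm, say with $|x_1|\le y_1$. Take a non-zero $(x_2,y_2)\in\La$ with $|y_2|<y_1$ and with $x_2\ge0$ least. Then $x_2\ge y_1$, and the rectangle $|X|<x_2$, $|Y|<y_1$ contains no non-zero lattice point. So $x_1y_2\le0$, and $x_2y_1$ is at most the covolume $\Delta$. The two vectors therefore have determinant less than $2\Delta$ and form a basis. After changing signs and possibly interchanging the coordinates, this basis is $(p,q)$, $(a,-b)$ with
$$
0\le a,q\le\min(p,b),\qquad(a,q)\ne(p,b),\qquad pb+qa=\Delta\le2.
$$
From $\rho(\La)\ge2$ we get $p\ge1$ and $s:=a+b\ge4/3$.

\emph{Case 1: $p\le7/4$.} Take $v=(p,q)$ and $v'=(a,-b)$. Then
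$$
P=\max\Big\{p+\frac{b-a}4,\ q+\frac{3a+b}4\Big\}.
$$
Since $b-a=2b-s$, the first entry is at most $p+1/p-1/3<2$. Call the second entry $P_2$.
\begin{itemize}
\item If $a,q\le1$, then $b\le2-qa$ gives $P_2\le q+\frac12+\frac14a(3-q)\le2$. Equality would force $a=q=p=b=1$, which is excluded.
\item If $q>1$, then $s\le2/q$ and $a\le2/q-q$. So $q\le\sqrt2$ and $P_2\le\frac q2+\frac3{2q}<2$.
\item If $a>1$, then $q+a\le q+b\le2/a$, so $P_2\le2/a<2$.
\end{itemize}
As $q\le2/p$, we have $\rho(v)=(3p+q)/2<3.2$ and $p+q\le3$. Also $\mu(v)=\max\{\frac14(3p-q),\frac12(p+q)\}$. If this exceeds $21/16$, then $p+q>21/8$. In that event $(p+q)s\le2\Delta$ gives $\rho(v')=3s/2<16/7$, and $\mu(v)+\rho(\La)<3/2+16/7<4$.

\emph{Case 2: $p>7/4$ and $s\le1.95$.} Here $b<8/7$, so $t:=b-a<16/7-s$. Take $v=(a,-b)$. Then $\rho(v)=3s/2<3$ and $\mu(v)\le b$. For $v'\in(p,q)+\Z v$ the number $y=v_1'-v_2'+t$ runs through a class modulo $s$. Choose $v'$ with $|y-t/4|\le s/2$. Then $\Sigma:=v_1'+v_2'=(2\Delta+t^2-ty)/s$ is positive, and
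$$
P=\max\Big\{s-\frac\Sigma4,\ \frac s2+\frac\Sigma4+\frac{|y|}2\Big\}\le\max\Big\{s,\ \frac{3s}4+\frac{16+3t^2}{16s}\Big\}.
$$
With $16/7-s$ in place of $t$, the last expression is convex in $s$. It is less than $1.99$ at $s=4/3$ and at $s=1.95$.

\emph{Case 3: $p>7/4$ and $s>1.95$.} Here $0.975<b<8/7$ and $a>0.807$. Hence
$$
p-a<1.25,\qquad q+b\le\frac{2-1.75b}{0.8}+b<1.35,\qquad p+q\le\frac2a<2.5.
$$
Take $v=(p-a,q+b)$ and $v'=(-p,-q)$. Then $P=\max(v_1,v_2)+(p+q)/4<2$, $\rho(v)<2.7$ and $\mu(v)<1.3$.\qed

\chapter{Orders of Small Discriminant}

In this chapter we show that the unit orders with $d\le2-\de$ are negligible. Only one unit of each order is used.

\section{A normal form}

For $\tau\ge1$ and $r\in\Z$ let $I$ be the ideal $(\tau,X-r)$ of $\Z[X]$. A polynomial $G$ lies in $I^2$ if and only if $\tau^2\mid G(r)$ and $\tau\mid G'(r)$.

\begin{lemma}\label{lem:normal}
Let $\CO\in O$, and let $f$ be the minimal polynomial of a unit $\ep\ne\pm1$ of $\CO$. There are positive integers $g\mid n\mid\tau$ and $k$, and integers $r,\be,\ga$, such that $[\CO:\Z[\ep]]=g^3k^2n^2\tau$ and
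\begin{equation}\label{eq:normal}
f=H^2+gkH\ell+gk^2nQ,\qquad H=(X-r)^2+n\be(X-r)+n\tau\ga,
\end{equation}
with $\ell\in I$ of degree at most $1$ and $Q\in I^2$ of degree at most $2$. The integer $r$ is prime to $\tau$. We may take it to be the least positive member of its class modulo $\tau$ which is prime to $k$, and we may take $0\le\be,\ga<k$.
\end{lemma}

\prf Write $\ep=r_0+g\theta$ with $r_0\in\Z$ and $\theta$ primitive in $\CO/\Z$. Let $F=X^4+b_1X^3+\dots+b_4$ be the minimal polynomial of $\theta$, and let $m=[\CO:\Z[\theta]]$. For $u\in K$ with conjugates $u_i$ put $\phi(u)=u_1u_2+u_3u_4$. By \cite{Bhargava}, the cubic resolvent field has an order $\mathcal R$ which contains $\phi(\CO)$ and has the same discriminant as $\CO$. So $\phi$ induces a quadratic map $\CO/\Z\to\mathcal R/\Z$. The element $\psi=\phi(\theta)$ has the same discriminant as $\theta$, and hence $[\mathcal R:\Z[\psi]]=m$.

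Choose a basis of $\CO/\Z$ in which $\theta,\theta^2,\theta^3$ have coordinates $(1,0,0)$, $(*,k_2,0)$, $(*,*,k_3)$ with $k_i>0$. Then $m=k_2k_3$. Choose a basis of $\mathcal R/\Z$ in which $\psi=(a,0)$ with $a>0$. Now $\phi=(B,A)$ is a pair of integral ternary quadratic forms with $B_{11}=a$ and $A_{11}=0$. Since $\phi(\theta^2)=\psi^2-2b_4$, we may assume that $A(\theta^2)=-m/a$.

For rational $y$ we have, modulo $\Q$,
$$
\frac{F(y)}{y-\theta}\equiv y^2\theta+y(\theta^2+b_1\theta)+\theta^3+b_1\theta^2+b_2\theta,\qquad
\phi\Big(\frac{F(y)}{y-\theta}\Big)\equiv F(y)\psi.
$$
The first element has coordinates $(H_0(y),k_2(y-r_1),k_3)$, where $H_0\in\Z[y]$ is monic quadratic and $r_1\in\Q$. At this point $A$ takes the value $0$ and $B$ the value $aF(y)$, identically in $y$.

The identity for $A$ gives $A_{12}=0$ and $A_{13}k_3=-A_{22}k_2^2=m/a$. So $k=A_{13}=k_2/a$ and $\al=-A_{22}=k_3/(ak_2)$ are integers, and $m=a^3\al k^2$. With $\be=-A_{23}$ and $\ga=-A_{33}$ it also gives
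$$
H_0=(y-r_1)^2+a\be(y-r_1)+a^2\al\ga.
$$
Thus $r_1$ is a root of a monic integral polynomial, so $r_1\in\Z$. The identity for $B$ reads $F=H_0^2+kH_0\ell_0+k^2aQ_0$, where $\ell_0$ and $Q_0$ are integral forms of degrees $1$ and $2$ in $y-r_1$ and $a\al$. Substitute $y=(X-r_0)/g$ and put $n=ga$, $\tau=n\al$, $r=r_0+gr_1$. This gives (\ref{eq:normal}), and the index is $g^6m=g^3k^2n^2\tau$.

As $f\in I$ and $f(0)=\pm1$, the integer $r$ is prime to $\tau$. The form (\ref{eq:normal}) is preserved when $r$ changes by a multiple of $\tau$. Finally, if $H=H_1+kn\ell_1$ with $\ell_1\in I$ linear, then
$$
f=H_1^2+gkH_1(\ell+2a\ell_1)+gk^2n(Q+\ell\ell_1+a\ell_1^2).
$$
So $\be$ and $\ga$ may be reduced modulo $k$.\qed

We call $(g,n,\tau,k,r,\be,\ga)$ a \emph{type} of $f$. From (\ref{eq:normal}),
$$
H(0)^2=(r^2-n\be r+n\tau\ga)^2\equiv\pm1\pmod k.
$$
For $k\le T^{O(1)}$ it follows that
\begin{equation}\label{eq:beta}
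\text{the other entries of a type leave $\lle\gcd(k,n)$ choices for $\be$.}
\end{equation}

\begin{lemma}\label{lem:diff}
Two such polynomials with the same type and the same constant term differ by $gkn\,XG$. Here $G\in I^2$ has degree at most $2$, and $G\equiv cH\pmod k$ for some $c\in\Z$.
\end{lemma}

\prf The difference has the form $gk(H\ell+knQ)$, with $\ell=l_1(X-r)+l_0\tau$ and $Q\in I^2$. It vanishes at $0$, and $H(0)$ is prime to $kn$. So $kn\mid\ell(0)$, and hence $n\mid l_1$. Then $\ell'=\ell/n$ is integral, and $\ell'\equiv cX\pmod k$ with $c=l_1/n$. We have $H\ell'+kQ=XG$, which gives the congruence. Since $n\tau\mid H(r)$, $n\mid H'(r)$ and $(\tau/n)\mid\ell'(r)$, the polynomial $XG$ lies in $I^2$. So does $G$, because $r$ is prime to $\tau$.\qed

\section{Three counting lemmas}

In this section $v$ is a bounded vector, $X_j=T^{m_j(v)}$, and all parameters are at most $T^{O(1)}$.

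\begin{lemma}\label{lem:roots}
There are $\lle\tau_0X_2$ pairs $(\tau,r\bmod\tau)$ with $\tau\le\tau_0$ for which $I^2$ contains an irreducible polynomial $f$ satisfying (\ref{eq:box}).
\end{lemma}

\prf Let $F$ be the binary form of $f$ and put $y=X_2/X_1$. By concavity $X_jy^{4-j}\le X_2y^2$ for $0\le j\le4$. The lattice $s\equiv rq\pmod\tau$ has a primitive vector with $|s|\le\sqrt{\tau y}$ and $|q|\le\sqrt{\tau/y}$. Then $F(s,q)\ll X_2\tau^2$.

Write $(s,q)=e(s_1,q_1)$ with $s_1,q_1$ coprime and $e>0$. Then $\tau=e\tau_1$ for an integer $\tau_1$, and $s_1\equiv rq_1\pmod{\tau_1}$. Hence
$$
F(s_1,q_1)=\tau_1^2N,\qquad0<|N|\ll X_2/e^2,\qquad|s_1q_1|\le\tau_1.
$$
If $s_1q_1=0$, then $\tau_1=1$ and $\tau^2\ll X_2$, which allows $O(X_2)$ pairs.

Otherwise $\tau_1^2N\equiv s_1^4\pm q_1^4\pmod{s_1q_1}$, and the right side is prime to the modulus. So $e,s_1,q_1,N$ leave $\lle\tau_0/(e|s_1q_1|)$ choices for $\tau_1$, and then at most $e$ choices for $r$. Summing over $N,s_1,q_1$ and $e$ gives the result.\qed

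\begin{lemma}\label{lem:quad}
Let $Y_0,Y_1,Y_2>0$ satisfy $Y_0Y_2\le Y_1^2$ and $Y_0\le Y_2$. Consider the triples $(\tau,r,G)$ with $\tau\asymp\tau_0$, $r\in(\Z/\tau)^\times$ and $0\ne G=G_0+G_1X+G_2X^2\in I^2$, where $|G_i|\le Y_i$. Their number is
$$
\lle\tau_0(Y_1+Y_2)+\frac{Y_0Y_1Y_2}{\tau_0}+\frac{Y_1Y_2}{\tau_0}.
$$
\end{lemma}

\prf Write $G=cG^*$ with $G^*$ primitive and $c>0$. Put $e=\gcd(c,\tau)$ and $\tau=e\tau_1$. Then $G^*\in(\tau_1,X-r)^2$. So $G_0^*G_2^*$ is prime to $\tau_1$, and $\tau_1^2\mid\disc G^*$. Moreover $G$ and $\tau$ leave at most $2e$ choices for $r$.

Suppose $G_0G_2\ne0$, so that $c\le Y_1$. Given $c,e,\tau_1$ and $G_1^*$, the number $4G_0^*G_2^*$ is determined modulo $\tau_1^2$. By the divisor bound the number of triples is
$$
\lle\sum_{c\le Y_1}\sum_{e\mid c}e\cdot\frac{\tau_0}e\cdot\frac{Y_1}c\Big(1+\frac{Y_0Y_2e^2}{c^2\tau_0^2}\Big)\lle\tau_0Y_1+\frac{Y_0Y_1Y_2}{\tau_0}.
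$$

If $G_0G_2=0$, then $\tau_1=1$. So $G=\tau X^i(aX+b)$ with $i\in\{0,1\}$ and $\tau\mid ar+b$. This leaves at most $e'=\gcd(a,b,\tau)$ choices for $r$. The number of these triples is
$$
\ll\sum_\tau\sum_{e'\mid\tau}e'\Big(\frac{Y_1+Y_2}{\tau e'}+\frac{Y_1Y_2}{(\tau e')^2}\Big)\lle Y_1+Y_2+\frac{Y_1Y_2}{\tau_0}.
$$
This proves the lemma.\qed

We also need to account for roots which are close together in $\C$. We use the fact that a semialgebraic subset of the unit cube, of dimension $i$ and bounded complexity, can be covered by $O(\om^{-i})$ balls of radius $\om$ (\cite{YC}, Chapter 5).

\begin{lemma}\label{lem:cells}
Let $\rho(v)\ge1$ and $0<\om\le1$. Divide $\R^3$ into cells with sides $\om X_1,\om X_2,\om X_3$. Consider the units $\ep$ with $\la(\ep)=v+O(1/L)$ and $\disc f\ll\om^2T^{2\rho(v)}$. Their vectors $(c_1,c_2,c_3)$ lie in $O(\om^{-2})$ cells. Those with a given value of $c_3$ lie in $O(\om^{-1})$ cells.
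\end{lemma}

\prf Call $|\theta-\theta'|/\max(|\theta|,|\theta'|)$ the relative distance of two roots. The product of the six relative distances is $O(\om)$. Let the least of them be $r$, attained by $\theta,\theta'$. We may assume that $r$ is smaller than a suitable constant, since otherwise $\om\gg1$.

Let $r'\le r''$ be the relative distances from $\theta$ to the other roots $\theta'',\theta'''$. The roots are not all of comparable size, so $r''\gg1$. Then $\theta'''$ is also far from $\theta'$, and $\theta''$ is far from at least one of $\theta',\theta'''$. Hence $r^2r'\ll\om$.

The function $f(X)/X^2$ has a critical point $\xi$ with $|\xi-\theta|\ll r|\theta|$. Indeed, otherwise its derivative would have almost constant argument on the segment $[\theta,\theta']$, over which it integrates to zero. We obtain
$$
f(\xi)/\xi^2\ll r^2r'\max(|\theta|,|\theta''|)\max(|\theta'|,|\theta'''|)\ll\om X_2.
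$$
Replacing $c_2$ by $c_2-f(\xi)/\xi^2$ produces a double root. So $c_2$ is within $O(\om X_2)$ of the real part of a zero of the discriminant, regarded as a polynomial in $c_2$. This polynomial has leading term $16c_4c_2^4$. As $c_1$ and $c_3$ vary, the real parts of its zeros form a semialgebraic surface, whose sections with $c_3$ constant are curves. The lemma follows.\qed

\section{Estimating the sum}

\begin{proposition}\label{pro:small}
Let $0<\de\le0.01$. The sum of $T^d$ over the unit orders with $R(\CU)\le x$ and $d\le2-\de$ is $\lle T^{4-2\de}$.
\end{proposition}

\prf In each $\CU$ choose a unit $\ep$ for which $v=\la(\ep)$ is as in Lemma \ref{lem:mink}. Inverting $\ep$ if necessary, we have $m_3\le m_1$. By concavity $m_3\ge\rho/6$, where $\rho=\rho(v)$.

Divide the orders into $\lle1$ classes, in each of which $v$, $d$ and $\lg|\disc f|$ are fixed up to $O(1/L)$, and the entries $g,n,\tau,k$ of the type have fixed orders of magnitude $g_0,n_0,\tau_0,k_0$. Put
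$$
\ka=g_0k_0n_0,\qquad M=g_0\ka^2\tau_0,\qquad|\disc f|^{1/2}\asymp T^{\rho-\nu}\quad(\nu\ge0).
$$
Then $MT^\nu\asymp T^{\rho-d}$. Let $\mathcal N$ be the number of polynomials $f$ in one class with a given $c_4$. We must bound $\mathcal NT^d$. If $\rho<1$ this is $O(T^{2\rho})$, so let $\rho\ge1$.

By Lemma \ref{lem:roots} and (\ref{eq:beta}), the number of types which occur is
$$
\lle k_0^2\tau_0\min(X_2,\tau_0)\le M\min(T^\mu,M).
$$

Let $T^{-\nu}\le\om\le1$. Two polynomials of the same type in the same cell give a polynomial $G$ as in Lemma \ref{lem:diff}, with $G_i\ll\om X_{3-i}/\ka$. We count the pairs consisting of a type and such a $G\ne0$.

Fix $(\tau,r,G)$ and the divisors $g,n$ of $\tau$, and let $c'$ be the content of $G$. As $H$ is monic, $G\equiv cH$ implies $\gcd(c,k)=\gcd(c',k)$. The congruence $G(r)\equiv cn\tau\ga\pmod k$ leaves at most $\gcd(k,c'n\tau)$ values of $\ga$. Summing over $k$ and using (\ref{eq:beta}), we find $\lle k_0n_0$ types. By Lemma \ref{lem:quad} the number of pairs is therefore
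$$
\lle\om MT^\mu+\frac{\om^3T^\rho}M+\frac{\om^2X_1X_2\ka}M.
$$

Within a type, $c_3$ is fixed modulo $gkn$. By Lemma \ref{lem:cells} the number of cells met by a type is both $O(\om^{-2})$ and $O(\om^{-1}(1+X_3/\ka))$. We use the second bound for the last term above, and the first bound otherwise. Since $\ka\le\sqrt M$, this gives
$$
\mathcal N\lle\om^{-2}M\min(T^\mu,M)+\om^{-1}MT^\mu+\frac{\om T^\rho}M+\frac{\om T^{\rho-m_3}}{\sqrt M}.
$$
If $d\le1.7$, take $\om=T^{-\nu/2}$. Then
$$
\mathcal NT^d\lle T^{\rho+\mu}+T^{(\rho+3d)/2}\ll T^{3.97}.
$$
If $1.7\le d\le2-\de$, take $\om=T^{-\nu}$. Then
$$
\mathcal NT^d\lle T^{2\rho-d}+T^{\rho+\mu}+T^{2d}+T^{\rho/3+3d/2}\ll T^{3.95}+T^{4-2\de}.
$$
The proposition follows.\qed

\chapter{Orders of Large Discriminant}

In this chapter $\CU$ is a unit order with $R(\CU)\le x$ and $d\ge2-\de_0/2$. Lemma \ref{lem:basis} applies to its lattice $\La$. Let $\ep,\eta$ be fundamental units with $\la(\ep)=v$ and $\la(\eta)=v'$ as in that lemma, and let $f$ be the minimal polynomial of $\ep$. Write $\rho,\mu,P$ for $\rho(v),\mu(v),P(v,v')$.

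The vectors $v,v'$ are bounded. So we may again work in one of $\lle1$ classes, in which $v,v',d$ are fixed up to $O(1/L)$ and $c_4$ is fixed. Relations between exponents are understood up to $o(1)$.

\section{A linear relation between four units}

The determinant formed from the conjugates of $\ep^{-1},1,\ep,\eta$ is $O(T^P)$. Its absolute value is an integer multiple of $T^d$, and $d\ge P+\de_0/2$. Hence it vanishes, and
\begin{equation}\label{eq:relation}
b\,\ep\eta=A(\ep),\qquad A=a_0+a_1X+a_2X^2,
\end{equation}
where $a_0,a_1,a_2$ and $a_3=b>0$ are integers without a common factor. The content of $A$ divides $b$, so $A$ is primitive. As $\ep$ and $\eta$ are independent, $A$ is not a monomial.

\begin{lemma}\label{lem:coeff}
We have $b\ll T^{(\rho-d)/2}$. Further, $a_j\ll T^{z_j}$ for $0\le j\le3$, where the $z_j$ depend only on the class and satisfy
$$
z_j\le P-\frac d2,\qquad z_0+z_2\le2z_1,
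$$
$$
z_0+z_1+z_2+z_3=3P-2d,\qquad z_0+z_1+z_2\le3P-\frac{\rho+3d}2.
$$
\end{lemma}

\prf Write $u_0,\dots,u_3$ for $\ep^{-1},1,\ep,\eta$, and let $\si$ run over the four embeddings of $K$. By linear programming duality for the assignment problem, there are real numbers $t_\si$ with sum zero such that the numbers
$$
y_j=\max_\si\,(\lg|\si u_j|-t_\si)
$$
have sum $P$. Clearly $y_j\ge0$ and $2y_1\le y_0+y_2$.

Fix $\si$, and let $\si'\ep$ and $\si''\ep$ be the largest and the smallest of the other three conjugates. Assigning the three embeddings to $u_0,u_1,u_2$ shows that $y_0+y_1+y_2\ge\lg|\si'\ep/\si''\ep|+t_\si$. Summing over $\si$ gives $y_0+y_1+y_2\ge\rho/2$. So the numbers $z_j=P-y_j-d/2$ satisfy the stated relations.

Let $\Delta_{\si j}$ be the minor of the matrix $(\si u_j)$ which omits $\si$ and $j$. Then $\Delta_{\si j}\ll T^{P-t_\si-y_j}$. Let $\CU^\vee$ be the dual of $\CU$ under the trace form. Define $\psi_j\in\CU^\vee$ by requiring ${\rm Tr}(\psi_ju)$ to be the determinant of $u$ and the three $u_i$ with $i\ne j$, in a fixed basis of $\CU$. Then $|\si\psi_j|=|\Delta_{\si j}|T^{-d}$.

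By (\ref{eq:relation}) we have $\psi_j=\pm a_j\psi$ for some $\psi\in K^\times$. Since the $a_j$ have no common factor, $\psi\in\CU^\vee$. The number $D(\CU)N(\psi)$ is, up to sign, the determinant of the integral form ${\rm Tr}(\psi uu')$ on $\CU$. It is therefore a non-zero integer, and
$$
a_j^4\le D(\CU)|N(\psi_j)|=T^{-2d}\prod_\si|\Delta_{\si j}|\ll T^{4z_j}.
$$
For $j=3$ the product of the minors is $|\disc f|$, which gives the bound for $b$.\qed

\begin{lemma}\label{lem:four}
The sum of $T^d$ over the orders for which $a_0a_2\disc A\ne0$ is $\lle T^{4-2\de_0}$.
\end{lemma}

\prf Fix $A$ and $b$, and let $\al,\al'$ be the roots of $A$. Taking norms in (\ref{eq:relation}) gives $a_2^4f(\al)f(\al')=\pm b^4$. So $a_2^4f(\al)$ and $a_2^4f(\al')$ are algebraic integers of size $T^{O(1)}$ dividing $a_2^4b^4$ in $\Q(\al)$. There are $\lle1$ possibilities for them, since there are $\lle1$ ideal divisors and each has $O(L)$ generators of this size.

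Put $b'=b/\gcd(b,\disc A)$, and let $p^l$ exactly divide $b'$, with $l>0$. Over the integers of $\overline{\Q}_p$, write $A$ as a product of two primitive linear factors. The square of their resultant is $\disc A$. So at each conjugate of $\ep$ one factor divides $\sqrt{\disc A}$, and the other is then divisible by $p^l$. Hence $f\equiv(X-\al)^i(X-\al')^{4-i}\pmod{p^l}$ for some $i$. This leaves $\lle1$ possibilities for $f$ modulo $b'$.

Two polynomials $f$ which agree in all these respects differ by $tXA$, where $t$ is an integer divisible by $b'$. By (\ref{eq:box}), $t\ll X_{3-j}/\max(1,|a_j|)$ for $j=0,1,2$. When $a_1=0$ we use $X_1X_3\le X_2^2$ here.

Now sum over $A$ and $b$. All $z_j$ are non-negative, because $a_0a_2b\ne0$ and $2z_1\ge z_0+z_2$. Also $\sum_b1/b'\lle1$ for each $A$. So for each $j\in\{0,1,2\}$ the number of $f$ is
$$
\lle T^{3P-2d}+T^{m_{3-j}+z_0+z_1+z_2-z_j}.
$$
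The mean over $j$ of the second exponent is $\frac13\rho+\frac23(z_0+z_1+z_2)\le2P-d$. Since $d>P$, the sum of $T^d$ is $\lle T^{2P}$.\qed

\section{Relations with three terms}

In the remaining cases $A$ equals $\pm(qX-s)$, $\pm X(qX-s)$ or $\pm(qX-s)^2$, with $q,s$ coprime and non-zero. Thus
$$
(s-q\ep)^e=\pm b\eta',\qquad e\in\{1,2\},
$$
where $\ep,\eta'$ are again fundamental units. It follows that $b$ is prime to $qs$. Put $B=b^{1/e}$ and
$$
\xi_1=q\ep,\qquad\xi_2=-s,\qquad\xi_3=s-q\ep.
$$
These elements have sum zero. Their norms are $\pm T^{4\al_i}$, where $\al_1=\lg|q|$, $\al_2=\lg|s|$ and $\al_3=\lg B$.

For each embedding $\si$ let $i(\si)$ be an index minimising $|\si\xi_i|$, the same for the two complex embeddings. The other two absolute values agree up to a factor $2$. Put
$$
l_\si=\lg\frac{\max_i|\si\xi_i|}{\min_i|\si\xi_i|},\qquad\ka=\sum_\si\lg\max_i|\si\xi_i|,\qquad H_i=\sum_{i(\si)=i}l_\si.
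$$
Then $4\al_i=\ka-H_i$, so $0\le H_i\le\ka$. Let $\Pi$ be the sum of $\min(l_\si,l_{\si'})$ over the unordered pairs $\si\ne\si'$ with $i(\si)=i(\si')$. Finally put
$$
\al=\al_1+\al_2+\al_3,\qquad W=2\ka-4\al=H_1+H_2+H_3-\ka,\qquad y=W-\Pi.
$$
All these numbers are bounded. We refine the classes so that they are fixed up to $O(1/L)$, and so that $e$, the indices $i(\si)$ and the sign of $N(\xi_3)$ are fixed.

\begin{lemma}\label{lem:three}
The number of polynomials $f$ in a class is
$$
\lle T^\mu+T^{P+\rho/2-d}+T^{y+(e-1)\al_3}.
$$
If $e=1$, then $d\le\frac32W-\Pi$.
\end{lemma}

\prf Fix $q,s,b$. Two polynomials $f$ take the same value at $s/q$, so they differ by $X(qX-s)G$ with $G=G_1X+G_0\in\Z[X]$. At a prime dividing $b$, all conjugates of $\ep$ are congruent to $s/q$ modulo $B$. So the $j$th Taylor coefficient of $f$ at $s/q$ is divisible there by $B^{4-j}$. This gives $B^3\mid G(s/q)$ and $B^2\mid G_1$ at these primes. Hence $(G_1,G_0)$ lies in a lattice contained in $B^2\Z^2$, of covolume at least $B^5$.

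Next we bound $G$ in $\R^2$. Consider the form $\Phi=\prod_\si(sX-q\,\si\ep\,Y)$ at the points $p_1=(0,1)$, $p_2=(1,0)$, $p_3=(1,1)$. Its factors take the values $\pm\si\xi_i$ at $p_i$. So its $j$th Taylor coefficient at $p_i$ is $O(T^{\ka-l})$, where $l$ is the sum of all but the $j$ largest $l_\si$ with $i(\si)=i$. The difference of two such forms is $XY(X-Y)\Gamma$, where
$$
\Gamma=(qs)^2(G_1sX+G_0qY).
$$
The coefficients of $\Gamma$ are $O(T^\ka)$, and there are two refinements.
\begin{itemize}
\item If exactly two embeddings have index $i$, with values $l\ge l'$, then $\Gamma(p_i)\ll T^{\ka-l'}$.
\item If exactly three have index $i$, with values $l\ge l'\ge l''$, then $\Gamma(p_i)\ll T^{\ka-l'-l''}$ and the coefficients of $\Gamma$ are $O(T^{\ka-l''})$.
\end{itemize}
All four embeddings cannot have the same index. For then $\La$ would have covolume $o(1)$, contrary to $\rho(\La)>1$. In every case $(G_1,G_0)$ lies in a convex set of area $O(T^{2\ka-\Pi}|qs|^{-5})$.

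If the points $(G_1,G_0)$ which occur are not collinear, their number is therefore $O(T^{2\ka-\Pi-5\al})$. Summing over the $O(T^{\al+(e-1)\al_3})$ triples $(q,s,b)$ gives the third term.

Suppose they are collinear, and put $m=\max(|q|,|s|)$. We have $qG_1\ll X_1$, $sG_0\ll X_3$ and $qG_0-sG_1\ll X_2$. Since $X_1X_3\le X_2^2$, both $qG_0$ and $sG_1$ are $O(X_2)$. So the number of points is $O(1+T^\mu/(B^2m))$. From $q^4f(s/q)=\pm B^4$ we see that $\min(|q|,|s|)$ divides $m^4\pm B^4$, which is non-zero unless $m=b=1$. Hence $b$ and $m$ leave $\lle1$ choices for $q,s$. Summing over $b\ll T^{(\rho-d)/2}$ and $m\ll T^{P-d/2}$ gives the first two terms.

For $i\ne j$ we have $qs(\si\ep-\si'\ep)=\pm(\si\xi_i\,\si'\xi_j-\si'\xi_i\,\si\xi_j)$. Multiplying over all pairs gives $|qs|^6|\disc f|^{1/2}\ll T^{3\ka-\Pi}$. If $e=1$, then $\ep\in\Z+b\,\CU$, so $[\CU:\Z[\ep]]\ge b^6$. Hence $d\le3\ka-6\al-\Pi$.\qed

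\section{Comparison with the regulator}

Put $R'=R(\CU)/(ex)$, so that $R'\le1/e$, and put $\Theta=\frac52W-2\Pi$.

\begin{lemma}\label{lem:compare}
(a) If the three infinite places have distinct indices and $\Theta\ge0$, then $\Theta(\Theta+2\al)\le16R'$.

(b) If two places have the same index and $e=1$, then $d+y\le3.81$.

(c) In all cases $y\le1.6\sqrt{R'}$.
\end{lemma}

\prf Write $l_1,l_2$ for the values of $l_\si$ at the real places and $l_3$ for the value at the complex place. Up to a common translation, $\la(\xi_i)$ is the sum of those of the vectors $(-l_1,0)$, $(0,-l_2)$, $(l_3,l_3)$ whose place has index $i$. The triangle with vertices $\la(\xi_i)$ has area $R'$.

(a) Renumber so that $(H_1,H_2,H_3)=(l_1,l_2,2l_3)$. Then $\Pi=l_3$ and
\begin{equation}\label{eq:reg}
16R'=8H_1H_2+4H_3(H_1+H_2),\qquad\Theta=\tfrac52W-H_3.
\end{equation}
Write the $H_i$ in increasing order as $t_1$, $t_1+t_2$, $t_1+t_2+t_3$, and let $\ka=t_1+t_2+t_3+t_4$. Then $t_j\ge0$ and $2\al=\frac12t_2+t_3+\frac32t_4$.

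If $H_3$ is the smallest, put $\Theta_0=4t_1+\frac52t_2$. In this case
$$
16R'=16t_1^2+24t_1t_2+8t_2^2+t_3(12t_1+8t_2).
$$
Otherwise put $\Theta_0=4t_1+\frac32t_2$. In this case
$$
16R'\ge16t_1^2+20t_1t_2+4t_2^2+t_3(8t_1+4t_2).
$$
In both cases $\Theta\le\Theta_0-\frac52t_4$ and $16R'\ge\Theta_0(\Theta_0+\frac12t_2+t_3)$. This proves (a). Since $y\le\frac25\Theta$, it also proves (c) when the indices are distinct.

(b) Now one $H_i$ vanishes, so $W$ is at most each of the other two. We may assume $y>0$. Up to interchanging the real places there are three cases.

Suppose that the real places share an index and $l_1\ge l_2$. Then $2R'=(l_1-l_2)l_3$ and $\Pi=l_2+l_3$. So $y\le\min(l_1-l_3,\,l_3-l_2)$. Hence $y\le\frac12(l_1-l_2)$ and $y\le l_3$, which gives $y^2\le R'$.

Suppose that the first real place and the complex place share an index, so that $2R'=|l_1-l_3|\,l_2$. If $l_1\le l_3$, then $\Pi=l_3+2l_1$ and $y\le\min(l_3-l_1,\,l_2-l_3-2l_1)$. Hence $y\le\frac12l_2$, and again $y^2\le R'$. In these two cases $d+y\le3.69$, by Lemma \ref{lem:mink}.

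If instead $l_1\ge l_3$, then $\Pi=3l_3$ and $y\le\min(l_1-l_3,\,l_2)$, so $y^2\le2R'$. For $e=1$ the lattice $\La$ contains $(0,l_2)$, and so $d\le\frac32l_2\le3/y$. On $0<y\le\sqrt2$ we have $y+\min(2.684,\,3/y)\le3.81$. This proves (b) and the rest of (c).\qed

Fix a small $\vartheta>0$. Call a unit order \emph{special} if $x/2<R(\CU)\le x$ and it has fundamental units $u_1,u_2$ with the following two properties. First,
\begin{equation}\label{eq:special1}
a_1u_1+a_2u_2+a_3=0,\qquad a_1a_2a_3\le T^\vartheta,
\end{equation}
with pairwise coprime positive integers $a_i$. Second, for a suitable numbering of the real embeddings, $z=-a_1u_1/a_3$ satisfies
\begin{equation}\label{eq:special2}
|z^{(1)}|\le T^{-1/4},\qquad|1-z^{(2)}|\le T^{-1/4},\qquad|z^{(3)}|\ge T^{1/4}.
\end{equation}

\begin{proposition}\label{pro:special}
We have $\pi(x)\lle T^4$. The orders whose unit order is not special contribute $O(T^{4-\de})$ to $\pi(x)$, for some $\de=\de(\vartheta)>0$.
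\end{proposition}

\prf By Propositions \ref{pro:class} and \ref{pro:small} and Lemma \ref{lem:four}, it remains to multiply the three terms of Lemma \ref{lem:three} by $T^d$. By Lemma \ref{lem:basis} the first two give $T^{4-\de_0}$ and $T^{3.65}$.

For $e=2$ we have $\al_3\le(\rho-d)/4$. So the third term gives the exponent
$$
d+\al_3+y\le\tfrac34\cdot2.684+\tfrac14\cdot3.3+1.6/\sqrt2<3.98.
$$
For $e=1$ it gives the exponent $d+y$. This is at most $3.81$ unless the indices are distinct. If they are distinct then $d+y\le\Theta\le4$, and $\Theta\le4-\vartheta/4$ when $\al\ge\vartheta/2$. This proves $\pi(x)\lle T^4$. Consequently $\pi(x/2)\ll T^3$.

We are left with $e=1$, distinct indices, $\al<\vartheta/2$ and $R'>1/2$. By (\ref{eq:reg}) we have $\ka^2\ge R'$, so $H_i\ge0.7-2\vartheta$ for all $i$. Divide the relation $\xi_1+\xi_2+\xi_3=0$ by the unit occurring in the term whose index is that of the complex place. After adjusting the signs of the units we obtain (\ref{eq:special1}) and (\ref{eq:special2}).\qed

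This proves Theorem \ref{thmC}.

\chapter{The Main Term}

\section{The families of special orders}

Let $a=(a_1,a_2,a_3)$ be a triple of pairwise coprime positive integers, and put $A=a_1a_2a_3$. Fix integers $b_1,b_2$ of size $O(A)$ with $a_1b_1+a_2b_2=-a_3$. The polynomials $\ell_1=a_2X+b_1$ and $\ell_2=-a_1X+b_2$ are primitive. If $u_1,u_2$ satisfy (\ref{eq:special1}), then
$$
\theta=(u_1-b_1)/a_2=(b_2-u_2)/a_1
$$
satisfies $u_i=\ell_i(\theta)$ and $\Z[u_1,u_2]=\Z[\theta]$.

For $e=(e_1,e_2)\in\{\pm1\}^2$ let $\CF(a,e)$ be the set of monic quartics $F\in\Z[X]$ with
$$
\prod_{F(\theta)=0}\ell_i(\theta)=e_i\qquad(i=1,2).
$$
We consider only pairs $(a,e)$ for which this set is non-empty, as it is for $a=(1,1,1)$. It then consists of the polynomials
$$
F_0+\ell_1\ell_2\,(g_1X+g_0),\qquad g=(g_1,g_0)\in\Z^2.
$$
The same formula defines $F$ for $g\in\Z_p^2$. If $\disc F\ne0$, let $w_p(F)$ and $j_p(F)$ be the quantities $w_p$ and $j$ of Chapter 1 for the order $\Z_p[X]/(F)$. They are locally constant. Let $r_p(F)$ be the number of distinct roots of $F$ in $\F_p$. If $j_p=0$, then
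\begin{equation}\label{eq:wp}
w_p=1+\frac{r_p-1}p+O(p^{-2}).
\end{equation}

\begin{lemma}\label{lem:local}
The following hold uniformly in $a$ and $e$. The mean of $r_p$ over $\Z_p^2$ is $1+O(1/p)$. For $j\ge1$, the set where $j_p\ge j$ lies in a union of classes modulo $p^{2j}$ of measure $O(\min(p^{-2},p^{-j/6}))$. The product
$$
\mathfrak S(a,e)=\prod_p\int_{\Z_p^2}w_p(F)\,dg
$$
converges absolutely, and $\mathfrak S(a,e)\asymp1$.
\end{lemma}

\prf Modulo $p$, every $F$ is prime to $\ell_1\ell_2$. Each $r\in\F_p$ with $\ell_1\ell_2(r)\ne0$ is a root with probability $1/p$. This gives the mean of $r_p$.

If $j_p>0$, then Dedekind's criterion gives $F\in(p,G)^2$ for some monic $G$ of degree $1$ or $2$ which is irreducible modulo $p$. For given $G$ this has probability at most $p^{-3}$ or $p^{-4}$ respectively. Summing over $G$ gives the bound $O(p^{-2})$.

Over $\overline\F_p$ a double root of $F$ determines $g$. So the $g$ for which $F$ has a double root lie on a curve. Hence $\disc F$, which is a polynomial in $g$ of degree at most $6$, is non-zero modulo $p$. A primitive polynomial of degree at most $6$ in one variable is divisible by $p^j$ on a set of measure $O(p^{-j/6})$. Applying this in each variable in turn, we find that $p^{2j}\mid\disc F$ on a set of measure $O(p^{-j/6})$.

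By (\ref{eq:wp}) and Proposition \ref{pro:class}, the integrals of $w_p$ and of $w_p^2$ are now $1+O(p^{-2})$. Since $w_p\ge(1-1/p)^5$, the last assertion follows.\qed

Put $c=a_1a_2/a_3$ and $Z=-a_1\ell_1(X)/a_3$. Then $\Psi(Z)=c^4F(X)$ is the characteristic polynomial of $z$. We define $s$ and $t$ by
\begin{equation}\label{eq:Psi}
\Psi=Z(Z-1)(Z^2+sZ+t)+e_1\Big(\frac{a_1}{a_3}\Big)^4(1-Z)+e_2\Big(\frac{a_2}{a_3}\Big)^4Z.
\end{equation}
We have $c^4\ell_1\ell_2=c^2a_1a_2Z(1-Z)$ and $dZ/dX=-c$. So $(s,t)$ runs through a translate of a lattice, generated by vectors of length at most $O(A^{O(1)})$, whose covolume $\Delta$ is given by the first of the formulae
\begin{equation}\label{eq:covol}
\Delta=\frac{(a_1a_2)^5}{a_3^3},\qquad|\disc F|^{1/2}=c^{-6}\,|\disc\Psi|^{1/2}.
\end{equation}

\section{Mean values of the Euler products}

We quote two results. The first is a weak form of the prime ideal theorem for $S_n$-fields in \cite{LTZ}. For every $\epsilon>0$ there is $C_1$ such that, for all but $O_\epsilon(Q^\epsilon)$ quartic $S_4$-fields $K$ with $D(\CO_K)\le Q$,
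\begin{equation}\label{eq:LTZ}
\#\{\mathfrak p\subset\CO_K:N\mathfrak p\le y\}-\#\{p\le y\}\ll_\epsilon\frac y{\log^2y}\qquad\big(y\ge(\log Q)^{C_1}\big).
\end{equation}
The second is van der Corput's inequality for the divisor function $\tau$ (\cite{Landreau}). For all $C_2,\epsilon>0$ there is $C_3$ such that
\begin{equation}\label{eq:vdC}
\tau(n)^{C_2}\ll\sum_{k\mid n,\ k\le n^\epsilon}\tau(k)^{C_3}.
\end{equation}

Let $A\le T^\vartheta$ and $T^{1/2}\le t_0\le T^2$. Let $\CB$ be the set of $F\in\CF(a,e)$ with $0\le t\le t_0$ and $|s|\le3\sqrt{t_0}$. For small $\vartheta$ we have $\#\CB\asymp t_0^{3/2}/\Delta$. Moreover $g$ is equidistributed on $\CB$ to every modulus up to $T^{1/100}$, with relative error $O(T^{-1/5})$. Let $\CB'$ consist of the $F\in\CB$ which define a field in $\CC$. For these put $w(F)=\prod_pw_p(F)$.

\begin{lemma}\label{lem:mean}
(a) We have $\sum_{F\in\CB'}w(F)^2\ll\#\CB$, uniformly in $a,e,t_0$.

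(b) For fixed $\epsilon>0$ and $N\ge2$, the number of $F\in\CB'$ with $|\prod_{p>N}w_p(F)-1|>\epsilon$ is at most $(O_\epsilon(1/N)+o(1))\,\#\CB$.
\end{lemma}

\prf Apply (\ref{eq:LTZ}) with $Q=T^{O(1)}$ and with $O(T^{1/10})$ exceptional fields. A field arises from $\lle1$ polynomials $F$, because $F$ is determined by the unit $u_1$, which has size $T^{O(1)}$. Also $w(F)\lle1$. So the exceptional fields are negligible.

Put $Y=L^{C_4}$ with $C_4$ large. For the other fields, partial summation in (\ref{eq:LTZ}) and the bound $n_p=1+O(j_p^3/p)$ give $\prod_{p>Y}w_p=1+o(1)$. Here we use $\sum_pj_p\ll L$.

Let $m$ be the index of $\Z[\theta]$ in $\CO_K$. The product of $1+3/p$ over $L/200<p\le Y$ is bounded. So (\ref{eq:wp}) and Proposition \ref{pro:class} give
$$
w(F)\ll\tau(m)^{O(1)}\prod_{p\le L/200}\Big(1+\frac{r_p-1}p\Big).
$$
The product depends only on $g$ modulo an integer less than $T^{1/100}$. By Lemma \ref{lem:local} its fourth moment is bounded. By (\ref{eq:vdC}) and the same lemma, each moment of $\tau(m)$ is
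$$
\ll\prod_p\Big(1+O\Big(\sum_{j\ge1}(j+1)^{C_3}\min(p^{-2},p^{-j/6})\Big)\Big)\ll1.
$$
The Cauchy--Schwarz inequality gives (a).

For (b), the proportion of $F$ with $j_p>0$ for some $p\in(N,Y]$ is $O(1/N)$. The mean square of $\sum_{N<p\le Y}(r_p-1)/p$ is $O(1/N)+o(1)$. Now use (\ref{eq:wp}) and Chebyshev's inequality.\qed

\section{Class numbers of orders in quartic fields of unit rank two}

We can now prove Theorems \ref{thmA} and \ref{thmB}. Recall that $w_p$, and hence $\mathfrak S$, depends on which of the two class numbers is used.

\begin{theorem}\textnormal{(Main Theorem)}\label{thm:final}
As $x\to\infty$,
$$
\sum_{\substack{\CO\in O\\ R(\CO)\le x}}h(\CO)\ \sim\ \frac1{16}\Bigg(\sum_{a,e}\frac{\mathfrak S(a,e)}{(a_1a_2)^5a_3^3}\Bigg)\frac{e^{4\sqrt x}}x.
$$
The series runs over the pairs $(a,e)$ for which $\CF(a,e)$ is non-empty. It converges and its sum is positive.
\end{theorem}

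\prf The last sentence follows from Lemma \ref{lem:local}.

\emph{Reduction to the families.} For $F\in\CF(a,e)$ let $R_F$ be the regulator of $u_1,u_2$. Put
$$
V(a,e)=\sum_F\frac{|\disc F|^{1/2}\,w(F)}{4\pi R_F},
$$
summed over the $F$ which define a field in $\CC$ and satisfy (\ref{eq:special2}) and $x/2<R_F\le x$. By (\ref{eq:class}), the term for $F$ is the sum of $h(\CO)R(\CO)/R_F$ over $\CO\supset\Z[\theta]$. If $u_1,u_2$ are fundamental in $\CO$, the summand is $h(\CO)$. Otherwise $R(\CO)\le x/2$. Each $\CO$ arises from $\lle1$ triples $(a,e,F)$, so the latter orders contribute $O(T^3)$ in all, by Proposition \ref{pro:special}.

Comparing (\ref{eq:special2}) with (\ref{eq:Psi}), we find
$$
t=|z^{(3)}|^2\big(1+O(T^{-1/4})\big),\qquad s=-2\,{\rm Re}\,z^{(3)}+o(1),
$$
and hence
\begin{equation}\label{eq:disc}
|\disc\Psi|=t^4\big(4t-s^2+o(t)\big).
\end{equation}
Put $k_i=\log(a_3/a_i)$. The values of $\Psi(0)$ and $\Psi(1)$ give, up to $O(T^{-1/4})$,
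$$
\log|u_i^{(i)}|=-\log t-3k_i,\qquad\log|u_1^{(2)}|=k_1,\qquad\log|u_2^{(1)}|=k_2.
$$
Therefore
\begin{equation}\label{eq:RF}
\sqrt{R_F}=\log t+\tfrac32(k_1+k_2)+O\Big(\frac{1+\log^2A}L\Big).
\end{equation}

Put $t_a=T(a_1a_2)^{3/2}a_3^{-3}$. For $A\le T^\vartheta$ and small $\vartheta$, the condition $R_F\le x$ implies $t\ll t_aA^{1/8}$. By Lemma \ref{lem:mean}(a), (\ref{eq:covol}) and (\ref{eq:disc}),
$$
V(a,e)\ll\frac{A^{1/2}t_a^4}{c^6\Delta\,x}=\frac{A^{1/2}}{(a_1a_2)^5a_3^3}\cdot\frac{T^4}x\le\frac{T^4}{A^2x}.
$$
This bound is summable over $a$. By Proposition \ref{pro:special} it therefore suffices to treat the triples with $A\le A_0$, and then to let $A_0\to\infty$.

For $A\le A_0$ and large $x$, each special order arises from exactly two triples $(a,e,F)$, which differ by interchanging $u_1$ and $u_2$. Indeed, fix the numbering of the real embeddings. By the formulae above, $R(\CU)$ determines the absolute values of the conjugates of $u_i$ up to bounded factors. A unit other than $\pm1$ with bounded conjugates would bound $D(\CU)$, and hence $R(\CU)$. So $u_i$ is determined up to sign, and the positivity of the $a_i$ fixes the signs. It remains to show that, for fixed $(a,e)$,
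\begin{equation}\label{eq:V}
V(a,e)\sim\frac{\mathfrak S(a,e)}{8(a_1a_2)^5a_3^3}\cdot\frac{T^4}x.
\end{equation}

\emph{The sum over one family.} By (\ref{eq:RF}), the condition $R_F\le x$ becomes $t\le(1+o(1))t_a$. Fix $\epsilon>0$ and consider the region
$$
\epsilon t_a\le t\le(1-\epsilon)t_a,\qquad s^2\le(4-\epsilon)t.
$$
By Lemma \ref{lem:mean}(a) and the Cauchy--Schwarz inequality, the terms outside it contribute $O(\epsilon^{1/2}T^4/x)$. Inside it, by Rouch\'e's theorem, $\Psi$ has real roots $O(1/t)$ and $1+O(1/t)$, and two non-real roots within distance $1$ of those of $Z^2+sZ+t$. So (\ref{eq:special2}) holds and $R_F\sim x$.

The region contains $\asymp T^{3/2}$ polynomials. We claim that all but $O(TL)$ of them define a field in $\CC$.

If $F$ were reducible, it would have a monic integral factor of degree $1$ or $2$ with real roots, whose resultants with $\ell_1$ and $\ell_2$ are $\pm1$. There are only finitely many such polynomials, and none shares a root with $\ell_1\ell_2$. But the real roots of $F$ tend to those of $\ell_1\ell_2$. So $F$ is irreducible for large $x$.

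Suppose that $K$ has a quadratic subfield $K_0$. The norms of $u_1$ and $u_2$ to $K_0$ determine the minimal polynomial of $z$ over $K_0$, and hence $F$. The first norm is a quadratic unit with conjugates of sizes $\asymp t$ and $\asymp1/t$. There are $O(T)$ such units, and each generates $K_0$. There are then $O(L)$ choices for the second norm. This proves the claim.

After scaling, the points $(s,t)$ become equidistributed in the region, jointly with $g$ in $\prod_{p\le N}\Z_p^2$ for each $N$. The functions $w_p$ are continuous almost everywhere, and their partial products are bounded in mean square. Lemma \ref{lem:mean}(b) controls the primes above $N$, and part (a) gives uniform integrability. So $w(F)$ may be replaced by $\mathfrak S(a,e)$. Letting $\epsilon\to0$, we obtain
$$
V(a,e)\sim\frac{\mathfrak S(a,e)}{4\pi x\,c^6\Delta}\int_0^{t_a}\!\int_{-2\sqrt t}^{2\sqrt t}t^2\sqrt{4t-s^2}\,ds\,dt=\frac{\mathfrak S(a,e)\,t_a^4}{8x\,c^6\Delta}.
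$$
This is (\ref{eq:V}), and the theorem follows.\qed

Our theorem and the results in unit rank one suggest the following, which we have not proved.

\begin{conjecture}
Fix a signature of degree $n$ and unit rank $r\ge1$. Let $\CO$ run over the orders in fields of this signature which have no proper subfield other than $\Q$. Then there is $C>0$ such that, as $x\to\infty$,
$$
\sum_{R(\CO)\le x}\#\,{\rm Pic}(\CO)\ \sim\ C\,\frac{\exp(n\,x^{1/r})}x.
$$
\end{conjecture}

\backmatter
\end{document}
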